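\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title[Non-existence of Lipschitz inertial manifolds]{Non-existence of Lipschitz inertial manifolds in two-dimensional Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

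\begin{document}

\begin{abstract}
An inertial manifold, in its classical form, is an invariant and exponentially attracting Lipschitz graph over finitely many eigenspaces of the linear part of an equation. We show that the Navier--Stokes equations on a flat two-torus, with a steady force and a prescribed nonzero mean velocity, need not have one. The same example has no $C^1$ inertial manifold of any dimension, over any base. The proof extends Romanov's parity obstruction to Lipschitz graphs, and constructs steady states whose linearizations have no stable real eigenvalue and satisfy an additional non-resonance condition.
\end{abstract}

\maketitle

\section{Introduction}

The global attractor of a dissipative partial differential equation often has finite fractal dimension. This does not by itself reduce the long-time dynamics to an ordinary differential equation. Inertial manifolds were introduced by Foias, Sell and Temam \cite{FST} to supply such a reduction. They are built as Lipschitz graphs over the first few eigenspaces of the linear part, under a spectral gap condition; see \cite{Zelik} for a survey.

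The gap condition fails for the two-dimensional Navier--Stokes equations, and the existence of an inertial manifold for them is a long-standing question. An affirmative argument by Kwak \cite{Kwak} was shown to be incorrect by Kostianko and Zelik \cite{KZkwak}. Ingimarson, Kukavica and Xu \cite{IKX} have recently constructed inertial manifolds on the round sphere. To our knowledge, the question has remained open on flat tori.

Negative results are available for other equations. Romanov \cite{Rom00,Rom14} observed that two steady states without stable real eigenvalues rule out a $C^1$ inertial manifold if their unstable dimensions have different parity. His argument uses tangent spaces. To exclude Lipschitz manifolds, Eden, Kalantarov and Zelik \cite{EKZ} and Kostianko and Zelik \cite{KZrda} constructed pairs of trajectories that merge faster than exponentially. All of these examples are obtained by designing the nonlinearity. In the Navier--Stokes equations the nonlinearity is fixed, and only the force can be chosen.

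In this work, we show that a steady force suffices. We prove that the parity argument survives for Lipschitz graphs under a non-resonance condition, and we construct steady states to which it applies. The main difficulty lies at high frequencies, where the force is small and cannot couple neighbouring real eigenvalues directly. We overcome it with the pseudospectrum of a parabolic shear flow. Its resolvent is exponentially large on long intervals of the real axis, a phenomenon discovered for the complex oscillator by Davies \cite{Davies} and explained in general in \cite{DSZ}. On these intervals, a very small perturbation is enough to carry a real eigenvalue away to infinity.

\subsection{Overview}
On $\T_\ell=(\R/\ell\Z)\times(\R/2\pi\Z)$, we consider
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=f,\qquad \operatorname{div}u=0,
\end{equation}
with a time-independent force of zero mean. The mean velocity $\bar u$ is conserved, and we fix it. Any other viscosity is obtained by scaling.

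\begin{theorem}\label{thm:intro}
For every $m$ there exist $\ell$, $\bar u$ and $f\in C^m(\T_\ell)$ for which \eqref{NS} has no inertial manifold that is a Lipschitz graph over finitely many eigenspaces of the Stokes operator, and no $C^1$ inertial manifold of any kind.
\end{theorem}

The precise version is Theorem~\ref{thm:main}. Our mean velocity is nonzero, and we make no claim about the case $\bar u=0$.

The steady states are assembled from localized flows, called modules, placed far apart on a long torus. A \emph{switch} creates two steady states of opposite parity, one of which has a small positive eigenvalue. \emph{Relays} move this eigenvalue up by a finite amount, and a \emph{cavity} moves it to infinity. \emph{Amplifiers} make the second steady state so different from the first that the cavity is inactive for it.

The results are stated in Section~\ref{sec:results}, and the parity obstruction is proved in Section~\ref{sec:parity}. Sections~\ref{sec:modules}--\ref{sec:cavity} construct the modules. Sections~\ref{sec:assembly} and \ref{sec:large} assemble them and exclude real eigenvalues. The non-resonance condition is treated in Appendix~\ref{app}.

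\section{Linearization about a steady state}

Let $H$ be the space of divergence-free $L^2$ fields of zero mean. Equation \eqref{NS} generates a semiflow $S_t$ on $\bar u+H$ with a compact global attractor $\mathcal A$. At a steady state $u$, the derivative $DS_t(u)=e^{-tL_u}$ is compact and injective, and $L_u$ is sectorial with compact resolvent. The spectral subspace $E^u(u)$ of $\{\re\lambda<0\}$ is tangent to a local unstable manifold contained in $\mathcal A$; see \cite{Temam}.

Write $\nabla^\perp=(-\partial_y,\partial_x)$ and $\{a,b\}=\nabla^\perp a\cdot\nabla b$, and let $\langle\cdot\rangle$ denote the mean in $y$. Every divergence-free field is steady for some force, and can be written as
\[
u=(R,V(x))+\nabla^\perp g,\qquad\langle g\rangle=0 .
\]
On vorticities $\omega=\Delta\psi$, the operator $L_u$ is the sum of $\cB(g,\psi)=\{g,\Delta\psi\}+\{\psi,\Delta g\}$ and of a shear part. The latter acts on the Fourier mode $e^{ijy}$ as the Orr--Sommerfeld operator
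\[
L_j\omega=-\omega''+R\omega'+(j^2+ijV)\omega-ijV''\psi,\qquad \psi''-j^2\psi=\omega .
\]
For the mean velocity $w=\langle\psi_x\rangle$, the eigenvalue equation reads
\begin{equation}\label{mean}
w''-Rw'+\lambda w=\tau',\qquad\tau=\tau(g,\psi)=-\langle g_x\psi_y+g_y\psi_x\rangle .
\end{equation}
For $\psi=e^{-ax+ily}$, $\chi=e^{-a'x-ijy}$ and $g=G(x)e^{i(j-l)y}$, integration by parts gives
\begin{equation}\label{triad}
\int\langle\chi\,\cB(g,\psi)\rangle\,dx=i(la'+ja)\big(a^2-(a+a')^2-l^2+(j-l)^2\big)\int Ge^{-(a+a')x}dx .
\end{equation}

We use two classical facts. First, eigenfunctions and adjoint eigenfunctions have the unique continuation property \cite{Aronszajn}. The second is the Liouville--Green (LG) theorem \cite[Ch.~6]{Olver} for $y''=(\kappa^2+e)y$. Suppose each point of a set is reached from a fixed base point by a \emph{progressive} path, that is, one on which $\re\int\kappa$ does not decrease. Suppose also that $\int(|\kappa^{-1/2}(\kappa^{-1/2})''|+|e/\kappa|)$ is small on these paths and that $\kappa'/\kappa^2$ is small. Then there is a solution with $y\sim\kappa^{-1/2}e^{\int\kappa}$ and $y'\sim\kappa y$ on the set. A bounded decrease of $\re\int\kappa$ only changes the constants in the error terms.

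Throughout, $k=\sqrt\lambda$. We fix a large integer $s\ge m+100$ and put $N=10s$. All flows are of class $C^{2s}$.

\section{Statement of results}\label{sec:results}

\begin{definition}
Let $P$ be a bounded projection of finite rank on $H$, let $O\subset PH$ be open, and let $\Phi:O\to\ker P$ be Lipschitz. The set $\cI=\bar u+\operatorname{graph}\Phi$ is a \emph{reducing graph} if it contains $\mathcal A$ and if, for each steady state $u$ and each $t>0$, the map $S_t$ sends a neighbourhood of $u$ in $\cI$ into $\cI$.
\end{definition}

An inertial manifold given as a graph is a reducing graph. This includes the inertial manifolds of any modified equation that agrees with \eqref{NS} near $\mathcal A$.

\begin{theorem}\label{thm:main}
There exist $\ell$, $\bar u$, $f\in C^m$ and a steady state $p$ such that every reducing graph has odd dimension and fails to be differentiable at $p$. In particular, there is no reducing graph over a sum of eigenspaces of the Stokes operator. Moreover, $\mathcal A$ lies in no finite-dimensional, positively invariant $C^1$ submanifold.
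\end{theorem}

We use the following conditions on a steady state $u$. Eigenvalues are counted with algebraic multiplicity.
\begin{enumerate}[label=(A.\arabic*)]
\item\label{A1} $L_u$ has no eigenvalue in $[0,\infty)$.
\item\label{A2} No odd number of non-real eigenvalues of $L_u$ has a real sum.
\end{enumerate}

\begin{proposition}\label{prop:parity}
Let $\cI$ be a reducing graph and let $u$ satisfy \ref{A1}. If $\cI$ is differentiable at $u$, or if $u$ satisfies \ref{A2}, then $\dim\cI\equiv\dim E^u(u)\pmod 2$.
\end{proposition}

\begin{theorem}\label{thm:states}
There exist $\ell$, $\bar u$, $f\in C^m$ and steady states $p,q\in\bar u+H$ such that $\dim E^u(p)$ is even, $\dim E^u(q)$ is odd, both states satisfy \ref{A1}, and $q$ satisfies \ref{A2}.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:parity} at $q$, the dimension is odd. Differentiability at $p$ would make it even. The Stokes eigenspaces have even dimension, because wavevectors come in pairs $\pm\xi$. Finally, the proof of Proposition~\ref{prop:parity} is local, so it applies to $C^1$ submanifolds as well.
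\end{proof}

\section{Proof of Proposition~\ref{prop:parity}}\label{sec:parity}

Write $L=L_u$, $E^u=E^u(u)$ and $n=\dim\cI$, and move $u$ to the origin. In the differentiable case we follow \cite{Rom00}. The tangent space is invariant and contains $E^u$. On its quotient by $E^u$, the operator $L$ has no real eigenvalue, so the quotient has even dimension.

Assume now \ref{A2}. Along a sequence $\epsilon\to0$, the maps defining $\epsilon^{-1}\cI$ converge pointwise, in the weak topology, to a Lipschitz map on $PH$. Let $\mathcal T$ be its graph. Since $e^{-tL}$ is compact, $e^{-tL}\mathcal T\subset\mathcal T$. Also $E^u\subset\mathcal T$. In the coordinate $Pv$, the spectral projection $\pi^u:\mathcal T\to E^u$ is a Lipschitz map which is a linear isomorphism on $PE^u$. It therefore has nonzero degree on nearby parallel slices. By the theorems of Rademacher and Fubini, $\mathcal T$ has a tangent plane $E$ at some point with $\pi^uE=E^u$.

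All secants of $\mathcal T$ lie in a cone $\|v\|\le C\|Pv\|$. Hence so does $e^{-tL}E$ for $t\ge0$. On this cone $\|e^{-L}v\|\ge c\|v\|$, because $e^{-L}$ is injective and weak limits of unit vectors in the cone are nonzero. Thus the $n$-vector representing $e^{-tL}E$ decays at most exponentially. Splitting off the spectrum with large real part, we see that it equals
\[
t^re^{-at}\big(\Omega(t)+o(1)\big),\qquad t\to\infty,
\]
where $\Omega$ is a trigonometric polynomial with $\inf\|\Omega\|>0$. Each exponent that occurs in this leading term is a sum of $n$ eigenvalues. Since $\pi^uE=E^u$, each such sum includes all the unstable eigenvalues.

The cone condition gives $\|\Lambda^nP\,\Omega(t)\|\ge c>0$. Hence the real trigonometric polynomial $\Lambda^nP\,\Omega$ has constant sign, and so nonzero mean. One of the sums is therefore real. Removing the unstable eigenvalues leaves $n-\dim E^u$ eigenvalues with a real sum, and they are non-real by \ref{A1}. By \ref{A2}, their number is even.\qed

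\section{Modules}\label{sec:modules}

\subsection{Roots, indices and partners}
A function on the cylinder $\R\times(\R/2\pi\Z)$ is \emph{localized} if the norm $|g|=\sup e^{\delta|x|}\sum_{|\alpha|\le s}|\partial^\alpha g|$ is finite, for a fixed small $\delta$. A \emph{module} is a flow on the cylinder with $R=0$, with $g$ and $V'$ localized, and with $V(\pm\infty)\ge1/2$. Later we also let $R$ be small and positive. For $\lambda\ge0$ we always solve \eqref{mean} from the right:
\begin{equation}\label{volterra}
w(x)=-\int_x^\infty\Gamma(x-x')\tau(x')\,dx',\qquad
\Gamma(x)=\frac{\nu_+e^{\nu_+x}-\nu_-e^{\nu_-x}}{\nu_+-\nu_-},
\end{equation}
where $\nu_\pm^2-R\nu_\pm+\lambda=0$. For $R=0$ we have $\Gamma=\cos kx$. Substituting $w$ into the equations for $j\ne0$ defines an operator $\cM(\lambda):H^4\to L^2$ on stream functions with $\langle\psi\rangle=0$.

Call a profile \emph{tame} if $V\ge1/2$ and $|V''|\le V$. For $R=0$ and real $\lambda$,
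\[
\im\int(L_j-\lambda)\omega\,\bar\psi=-j\int\Big(V\big(|\psi'|^2+j^2|\psi|^2\big)+\tfrac12V''|\psi|^2\Big).
\]
Hence the operator $\cM^0(\lambda)$ of a tame shear is invertible, also with small exponential weights and small $R$. Choose such a shear that differs from the module by localized terms. Then $\cM(\cM^0)^{-1}$ is the identity plus a compact operator, analytic in $\lambda$. The points $\lambda\ge0$ at which it is not invertible are the \emph{roots} of the module. If $0$ is not a root, its Leray--Schauder index at $\lambda=0$ is the \emph{index} of the module. A pure shear has index $+1$, since its operators are complex linear.

Suppose that the localized terms converge in norm, that the tame profiles converge locally with uniform bounds, and that $R\to0$. Then $(\cM^0)^{-1}$ converges strongly, and the compact operators converge in norm, locally uniformly in $\lambda$. We refer to this as \emph{stability}.

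For $\lambda>0$, we may add to \eqref{volterra} an incoming wave $\re(Ze^{ikx})$. If $\lambda$ is not a root, $w$ tends to another such wave as $x\to-\infty$. The real $2\times2$ \emph{transfer matrix} $T(\lambda)$ maps the first amplitude to the second. For $R>0$ we use the waves $e^{Rx/2}\re(Ze^{ik_Rx})$, where $k_R^2=\lambda-R^2/4$. At a simple root, $T$ has at most a simple pole with a residue of rank one. We call the root \emph{coupled} if the pole is present.

A module $p$ is a \emph{partner} of $q$ if they are steady for the same force. Then $W=V_p-V_q$ satisfies $2W'=\tau(g_p,g_p)-\tau(g_q,g_q)$. We call $W(+\infty)$ the \emph{input} and $W(-\infty)$ the \emph{output}. For a given input, the derivative of the remaining equation with respect to $g_p$ is $\cM_p(0)$. Partners without the root $0$ therefore persist under small changes of $q$ and of the input.

\subsection{Large roots}
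Let $I_n=[n,n+1]$ and $K=|j|+k$, and let $v=\nabla^\perp\psi$. We use the norms
\[
\|f\|_Y^2=\sum_j\Big(\sum_n\|f_j\|_{L^2(I_n)}\Big)^2,\qquad
\|\omega\|_X^2=\sum_j\sup_n\|(K\omega_j,\omega_j',v_j)\|^2_{L^2(I_n)} .
\]
Then $\|\cB(g,\psi)\|_Y\le C|g|\|\omega\|_X$. The same holds with any weight $\varpi_j$ such that $\varpi_{j+l}\le(1+|l|)^{s-10}\varpi_j$.

\begin{lemma}\label{lem:abs}
Let $V\ge1/2$ and $\sum_n\sup_{I_n}(|V'|+|V''|)<\infty$. Let $j\ne0$ and $|R|\le|j|/16K$, and let $K$ be large in terms of the bounds on $V$. Then $(L_j-\lambda)\omega=f$ has a unique bounded solution, and, with an absolute constant $C_0$,
\begin{equation}\label{abs}
\|\omega\|_X\le C_0\|f\|_Y,\qquad\|\omega\|_X\le C_0\frac K{|j|}\sup_n\|f\|_{L^2(I_n)} .
\end{equation}
\end{lemma}

\begin{proof}
Take $j>0$. The term $jV''\psi$ is $O(K^{-1})\|\omega\|_X$ in $Y$, so it is absorbed by a Neumann series. For the rest put $\kappa^2=ijV+j^2-\lambda+R^2/4$. Then $|\kappa|^2\ge cK$, and LG applies on $\R$. Let $\kappa_0$ be the value of $\kappa$ for $V=1/2$. We have $\re\kappa\ge\re\kappa_0\ge j/4|\kappa_0|$, so the Green function satisfies
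\[
K|G|+|\partial_xG|\le CK|\kappa_0|^{-1}e^{-j|x-x'|/8|\kappa_0|}.
\]
Both estimates follow, since $|\kappa_0|+j\ge cK$.
\end{proof}

Integrating by parts twice in \eqref{volterra} bounds the mean mode by $C|g|\|\omega\|_X$. Consequently there is an absolute $\epsilon_0$ such that modules with $V\ge1/2$ and $|g|\le\epsilon_0$ have no large roots. All our modules will satisfy $|g|\le\epsilon_0$.

\begin{lemma}\label{lem:couple}
Let $g$ and $V'$ have compact support. A simple root $\mu>0$ becomes coupled after an arbitrarily small, compactly supported change of $g$, made far from the original support.
\end{lemma}

\begin{proof}
Let $\psi$ and $\chi$ be real right and left null vectors. The residue is the tensor product of the emitted amplitude $\int\tau(g,\psi)e^{-ikx}$ and of the functional $w\mapsto\int\chi(w\Delta g_y-w''g_y)$ on incoming waves.

Suppose the first factor vanishes. Then $w=0$ far to the left, so $\psi\ne0$ there by unique continuation. Along a sequence $X\to\infty$, the normalized translates of $\psi$ from $x=-X$ converge to a nonzero sum of exponentials. Let $\psi_X$ be the size of $\psi$ near $-X$, and vary $g$ by a function $h$ of unit size supported there. By \eqref{volterra}, this changes $\cM\psi$ only on $\operatorname{supp}h$. Hence $\mu$, and $\psi$ on $\operatorname{supp}g$, vary by $O(e^{-\delta X}\psi_X)$. The direct variation of the amplitude is $\int\langle h(2\psi_{xy}-ik\psi_y)\rangle e^{-ikx}$. Since $\psi$ is real, it is at least $c\psi_X$ for a suitable $h$. So the first factor can be made nonzero.

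For the second factor, argue in the same way with $\chi$, far to the right. The direct variation on $e^{ikx}$ is $-\int he^{ikx}(\Delta+2ik\partial_x)\chi_y$, and $\chi_{xy}$ does not vanish identically.
\end{proof}

\section{Switches, relays and amplifiers}

\subsection{A resonant profile}
In this section $\beta=(1-\lambda+iV)^{1/2}$.

\begin{lemma}\label{lem:profile}
For each $\lambda_*\ge0$ there is a smooth profile $V\ge1$, constant near $\pm\infty$, with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item For $j\ge1$ and $\lambda\ge0$, the operator $L_j-\lambda$ is singular only when $(j,\lambda)=(1,\lambda_*)$.
\item This eigenvalue is simple, and compactly supported variations of $V$ move it in every complex direction.
\item Far to the right, its stream function is $\varphi=a_1e^{-x}+a_2e^{-\beta x}$ with $a_1a_2\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
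For $j=1$ the equation is equivalent to
\[
\psi''=\Sigma-iV\psi,\qquad\Sigma'=\Theta+(2-\lambda+2iV)\psi',\qquad\Theta'=-\beta^2\psi .
\]
No derivative of $V$ appears, so we may work with step profiles, as in \cite{Drazin}, and smooth them afterwards. Where $V$ is constant, a solution consists of a potential part, spanned by $e^{\pm x}$, and a viscous part, spanned by $e^{\pm\beta x}$.

Consider a step at $0$ from a large level $V_-$ to $V_+=r^2V_-$. Let $\psi_\pm$ be the potential parts and $B_\pm e^{-\beta_\pm|x|}$ the viscous parts. Continuity of $(\psi,\psi',\Sigma,\Theta)$ gives, up to relative errors $O(\beta_-^{-2})$,
\begin{gather*}
\psi_++B_+=\psi_-+B_-,\qquad \beta_-(rB_++B_-)=\psi_+'-\psi_-',\\
r^2(\psi_++2B_+)=\psi_-+2B_-,\qquad r^2\psi_+'=\psi_-' .
\end{gather*}
In terms of $Z=-\psi_\pm/\psi_\pm'$, we obtain
\[
Z_-=\frac{2-r}{r(2r-1)}Z_+-\frac{e(r)}{\beta_-}+O(\beta_-^{-2}),\qquad e(r)=\frac{2(r-1)^2(r+1)}{r^2(2r-1)} .
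\]
Crossing a constant piece of length $d$ leftwards adds $d$ to $\operatorname{arcoth}Z$.

Take the levels $\Lambda/9,\Lambda,r^2\Lambda,\Lambda,\Lambda/9$, the three inner ones having lengths $d,d_1,d_1$. Let $\beta$ refer to the level $\Lambda$. Starting from $Z=1$ on the right, the first step gives $Z=-15+32/\beta$. As $d_1\to0$, the next two steps together subtract $2e(r)/\beta$. By symmetry, decay on the left requires $Z=15-32/\beta$ at the last step. For fixed $d_1$, the eigenvalue condition is therefore
\[
E_0(d,r)+\beta^{-1}E_1(d,r)+O(\beta^{-2})=0,
\]
with $E_0,E_1$ real and the error small in $C^1$. As $d_1\to0$,
\[
E_0\to d-\log\tfrac87,\qquad E_1\to\frac{e(r)-32}{112}.
\]
On $(\frac12,1)$ the function $e$ decreases from $\infty$ to $0$ with $e'<0$. So $(E_0,E_1)$ has a nondegenerate zero for small $d_1$. Since $\arg\beta\to\pi/4$, the eigenvalue condition at $\lambda_*$ has a nondegenerate solution $(d,r)$ for large $\Lambda$. At the rightmost step $\psi_-/\psi_+\to-5/3$, so $B_+\approx(\psi_--\psi_+)/(1+\frac13)\ne0$. This gives (iii). Now smooth the profile.

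Adding a constant $c$ to $V$ replaces $\lambda$ by $\lambda-ic$. Solve for $(d,r)$ as a function of $c$. If the eigenvalue were multiple for all small $c$, this function would be constant, and there would be a segment of eigenvalues. This is impossible, so (ii) holds after a small shift.

By Lemma~\ref{lem:abs}, any other real eigenvalues $(j,\lambda)$ lie in a compact set. Among nearby profiles with the eigenvalue $\lambda_*$, choose one that maximizes the number of distinct eigenvalues near this set. These then depend analytically on the profile, and it suffices to show that none of them stays real. Otherwise $\im\delta\lambda=\im(a\,\delta\lambda_*)$ for all variations $\delta V$ and some constant $a$. Constant variations give $\re a=j$, so $a\ne0$.

Now take $\delta V$ far to the right, where $V=V_\infty$, and let $\beta$ refer to this level. The density of $\delta\lambda$ is an exponential polynomial with rates $2j$, $j+\kappa$ and $2\kappa$, where $\kappa^2=j^2-\lambda+ijV_\infty$. By \eqref{triad} and (iii), the density of $\delta\lambda_*$ contains the rate $2\beta$ or $1+\beta$. That rate must equal $2\kappa$ or $j+\kappa$. Compare imaginary parts of $\kappa^2$, using $0<\im\beta\ll V_\infty$. The equation $2\beta=j+\kappa$ forces $3<j<4$, and $1+\beta=2\kappa$ forces $j<1$. The other two equations force $(j,\lambda)=(1,\lambda_*)$. This proves (i).
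\end{proof}

\begin{remark}
For $\lambda_*=0$, this is a neutral wave of speed zero in a strictly positive flow. Thus the speed of a neutral viscous wave can lie outside the range of the velocity, a possibility which the bounds of \cite{Joseph} leave open.
\end{remark}

Let $\chi$ denote the adjoint mode, normalized by $\int\chi(\varphi''-\varphi)=1$.

\subsection{The three elementary modules}

\begin{lemma}[Switch]\label{lem:switch}
For small $\epsilon$ there is a module $q$ of index $-1$ with exactly one root, which is simple and of order $\epsilon^2$. It has a partner $p$ of index $+1$ without roots, with input $0$ and a positive output of order $\epsilon^2$. Moreover $T_q(\lambda)\to I$ as $\epsilon\to0$, for each $\lambda>0$.
\end{lemma}

\begin{proof}
Take the profile for $\lambda_*=0$ and move its eigenvalue to $\epsilon^2\sigma$. Add the non-shear part $\epsilon h$, where
\[
h=\re\big(e^{x}\eta(x-X)e^{iy}\big),\qquad\eta\in C_c^\infty,\quad\int\eta=i/\bar a_1,\quad\int\eta^2=0 .
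\]
Change the force of this flow by a term with curl $\epsilon^3\re(f_0\Delta(\varphi e^{iy}))$. We seek steady perturbations $\psi=\epsilon\re(\zeta\varphi e^{iy})+O(\epsilon^2)$ whose mean part $W$ vanishes at $+\infty$. The terms of order $\epsilon^2$ lie in the modes $0$ and $\pm2$, which can be solved for by Lemma~\ref{lem:profile}(i). Lyapunov--Schmidt reduction gives $F(\zeta)=f_0+O(\epsilon)$ with a cubic polynomial $F$. We compute it as $X\to\infty$, using $\re\beta>1$.

The stress produced by $h$ and $\zeta\varphi$ is $\tau=\frac12\re(i\overline{a_1\zeta}(\eta'+2\eta))+o(1)$. To the left of $\operatorname{supp}h$ it produces $W=\epsilon^2(\re\zeta+o(1))$. Acting on $\zeta\varphi$, this $W$ contributes $i\zeta\re\zeta+o(1)$ to $F$. Acting on $h$, it contributes a multiple of $\int\tau\eta$, up to $o(1)$. The coefficient of $\bar\zeta$ in that term is a multiple of $\int\eta^2=0$. The second harmonic produced by $h$ and $\zeta\varphi$ acts back through $h$, and this term is complex linear in $\zeta$. The other quadratic terms are $o(1)$, since $\varphi$, $\chi$ and the second harmonics decay at least like $e^{-|x|}$ away from their sources. Therefore
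\[
F(\zeta)=(\sigma+\sigma_X)\zeta+i\zeta\re\zeta+\gamma|\zeta|^2\zeta+o(1),
\]
with $\gamma$ independent of $X$.

Choose $\rho>0$ small, then $X$ large, and put $\sigma=i\rho-\sigma_X$ and $f_0=-3i\rho^2/16$. Then $\rho^{-2}F(\rho\zeta)$ is $C^1$ close to $i\zeta(1+\re\zeta)$. The latter takes the value $-3i/16$ at $\zeta=-\frac14$ and at $\zeta=-\frac34$. The eigenvalues of its Jacobian there are $\pm i\sqrt{3/8}$ and $\pm\sqrt{1/8}$, respectively. These two solutions give $p$ and $q$.

The same reduction turns $\cM(\lambda)$, for small $\lambda$, into $\epsilon^2DF-\lambda$ to leading order. This gives the roots and the indices; other roots are excluded by stability and Lemma~\ref{lem:abs}. The output is $\epsilon^2(\rho/2+o(\rho))$.
\end{proof}

\begin{lemma}[Relays]\label{lem:relay}
Given $\Lambda$, there is $W_1>0$ with the following property. Let $0<W_0<W_1$ and $0<\mu<\Lambda$, and let $\epsilon$ be small in terms of these. If $\mu\le a\le\Lambda$ and $b-a\in[\epsilon,2\epsilon]$, there is a module of index $+1$ whose only roots are $a$ and $b$. They are simple and can be varied independently, and $T=I+O(\epsilon^2)$ on $[\mu,\Lambda]$. Each input $W\in[W_0/2,2W_0]$ has a partner of index $+1$ without roots, with output $W+O(\epsilon^2)$.
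\end{lemma}

\begin{proof}
By Lemma~\ref{lem:profile}(ii) and compactness, finitely many smooth families of profiles realize all $\lambda_*\in[0,\Lambda+1]$. For small $W>0$, none of the profiles $V+W$ has a real eigenvalue $\lambda\ge0$.

Add $g=\epsilon'\re(G(x)e^{2iy})$, with $G$ supported far to the right. The reduced operator near $\lambda_*$ is $\zeta\mapsto(\lambda_*-\lambda)\zeta+\epsilon'\delta_G\bar\zeta$ to leading order. In \eqref{triad} with $j=1$ and $l=-1$, the coefficient is nonzero for $(a,a')=(\bar\beta,1)$ and for $(a,a')=(1,\beta)$. By Lemma~\ref{lem:profile}(iii), one of these occurs, so we can choose $G$ with $\delta_G\ne0$. The roots are then $\lambda_*\pm\epsilon'|\delta_G|+O(\epsilon'^2)$. The mean is coupled only to even modes, which gives the estimate for $T$. The partner comes from the implicit function theorem at the shear $V+W$.
\end{proof}

\begin{lemma}[Amplifiers]\label{lem:amp}
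Let $J\subset(0,\infty)$ be compact. There is $G\in C_c^\infty$ such that, for small $\epsilon$, the module $V=1$, $g=\epsilon\re(Ge^{iy})$ has index $+1$ and no roots. Each input $W\in J$ has a partner with the same properties, and the output exceeds $W$ by an amount of order $\epsilon^2$.
\end{lemma}

\begin{proof}
To first order, the partner has $\hat G_p=\hat G\,(1+\xi^2+i)/(1+\xi^2+i+iW)$, so $|\hat G_p|<|\hat G|$. The output minus the input is
\[
\frac{\epsilon^2}{4\pi}\int\xi\big(|\hat G_p|^2-|\hat G|^2\big)\,d\xi+O(\epsilon^3).
\]
The integral is positive for $G=e^{-x^2-ix}$, and hence for a truncation of it. The remaining claims follow from stability and Lemma~\ref{lem:abs}.
\end{proof}

\section{The cavity}\label{sec:cavity}

\subsection{A parabolic profile}
Let $V=v(x^2-1)+c$ on $[-b,b]$, with $c$ small and $b$ large. Continue it smoothly, with $V\ge1$, to a constant near $\pm\infty$. Fix $x_0\in(1,2)$. For $j>0$ put
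\begin{gather*}
\sigma=\sigma_j=(\lambda-j^2)/j,\qquad a^2=1-(c+i\sigma)/v,\\
\Phi_-=2e^{i\pi/4}\sqrt v\int_a^{x_0}\sqrt{x^2-a^2}\,dx,\qquad\Phi_+=\Phi_-+i\pi e^{i\pi/4}\sqrt v\,a^2 .
\end{gather*}
Let $c=0$ and $\sigma\ge0$, and write $x_0=a\cosh\theta$. Then $\re\theta$ and $\im\theta$ lie in $[0,\pi/2)$, and
\[
\sqrt{2v}\,\partial_\sigma\re\Phi_-=-\re\theta-\im\theta<0,\qquad
\sqrt{2v}\,\partial_\sigma\re\Phi_+=\pi-\re\theta-\im\theta\ge\tfrac\pi2-\operatorname{arsinh}2>0 .
\]
Also $\re\Phi_-(0)>0$. If $x_0$ is close to $1$, then $\re\Phi_+(v)=\re\Phi_-(v)<0$. So both real parts are negative precisely on an interval $(\sigma_-,\sigma_+)$ with $\sigma_->0$. Its length is proportional to $v$, and we choose $v$ so that the length is $3$. These facts persist, up to small changes, for small $c$.

We call the modes $\pm j$ \emph{active} if $\sigma_j\in[\sigma_-,\sigma_+]$. Since $\sigma_{j+1}=\sigma_j-2+O(1/j)$, for large $\lambda$ there are one or two active $j>0$. For the modes with $|j|>k/2$, we omit the interval $(1-b,x_0)$ from the norm $X$. Put $\hat\kappa=(iV(x_0)-\sigma)^{1/2}$.

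\begin{lemma}\label{lem:cav}
Let $K$ be large, let $R$ be as in Lemma~\ref{lem:abs}, and let $f=0$ on $(-b,x_0)$. If $j\ne0$ is not active, then \eqref{abs} holds, with a constant depending only on $x_0$, $v$ and $b$. If $j>0$ is active, the bounded solutions of $(L_j-\lambda)\omega=f$ are
\[
\omega=G_jf+z\phi_j,\qquad\text{where}\quad\gamma_jz=\int\chi_jf .
\]
Here $G_jf$ obeys \eqref{abs}. For $x\ge x_0$, the functions $\phi_j$ and $2\sqrt j\hat\kappa\chi_j$ are asymptotic to the decaying LG solution that equals $1$ at $x_0$. For $x\le1-b$ they are exponentially small in $\sqrt j$. All terms are locally holomorphic in $\lambda$, and for some $c_1>0$
\begin{equation}\label{gamma}
\gamma_j=-i(1+o(1))e^{\sqrt j\Phi_-}-i(1+o(1))e^{\sqrt j\Phi_+}+O(e^{-c_1\sqrt j}).
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu=j\sigma$ and $\varrho=(j+|\mu|)^{1/2}$, and fix a small $\epsilon$. If $\mu\le-\epsilon j$, then $\re\kappa$ is positive everywhere. If $\mu\ge\epsilon j^2$, then $\re\int\kappa$ varies by a bounded amount over the region where $V$ is not positive. In both cases the proof of Lemma~\ref{lem:abs} applies. In the remaining range, $\varrho\ll j$.

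\emph{Step 1: reduction to second order.} Take a fixed rhombus $\Omega\supset[-b,b]$ with a real diagonal, and extend the parabola to it. The variables $\zeta_\pm=\psi'\pm j\psi$ satisfy $\zeta_\pm'=\pm j\zeta_\pm+\omega$. The vector $\mathbf y=(\omega,\omega'/\varrho)$ satisfies a system with coefficients $O(\varrho)$. Integrate the Riccati equations for an invariant plane $\zeta_\pm=H_\pm\mathbf y$ along segments from the right and left vertices, respectively. This is a contraction on holomorphic functions, and gives $H_\pm=O(1/j)$. The equation becomes
\begin{equation}\label{second}
-\omega''+(R+e_1)\omega'+(ijV-\mu+e_0)\omega=\tilde f .
\end{equation}
Here $e_0,e_1=O(1/j)$ are holomorphic on $\Omega$, and we set them and $H_\pm$ to zero on the real line outside $[-b,b]$.

The difference $\tilde f-f$ comes from $\zeta_\pm-H_\pm\mathbf y$. It is given by kernels $O(e^{-j|x-x'|/2})$ acting on $f/j$, and on the values of $\mathbf y$ for $|x|\ge b$. So its size is $o(1)(\|f\|_Y+\|\omega\|_X)$. Its tails in the omitted interval decay faster than solutions of \eqref{second} can grow. It is therefore absorbed by a Neumann series, which changes $\gamma_j$ by an exponentially small amount. It suffices to study \eqref{second}.

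\emph{Step 2: reduction to a reflection coefficient.} Let $\omega_\pm$ be the solutions decaying at $\pm\infty$. Let $\omega_1$ be a growing LG solution on $x\ge x_0$, with $\omega_1(x_0)=\omega_+(x_0)=1$. Define $\gamma$ by $\omega_-\propto\omega_++\gamma\omega_1$.

Across $[-2,x_0]$, any solution grows or decays by at most a factor $Ce^{Cj/\varrho}$, with $C$ independent of $b$. Across $[1-b,-2]$, the LG exponent is at least $c_1bj/\varrho$. For large $b$, signals between $x\le1-b$ and $x_0$ are therefore attenuated in both directions.

On $x\ge x_0$, a decaying solution has the form
\[
z\omega_++\int\frac{\omega_1(x_<)\omega_+(x_>)}{\mathcal W}\tilde f,
\]
where $\mathcal W$ is the Wronskian. Matching at $x_0$ gives $\gamma z=\int\omega_+\tilde f/\mathcal W$, plus the attenuated contribution from the left. This is the stated representation. If $|\gamma|\ge1/2$, we can solve for $z$ and obtain \eqref{abs}. It remains to compute $\gamma$.

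\emph{Step 3: large $\sigma$.} If $\sigma$ exceeds a constant depending on $b$, then $\kappa\approx i\sqrt\mu$ on a rhombus slightly larger than $[-b,b]$. Paths from its top and bottom vertices are progressive. They give two LG solutions $e^{\pm\int\kappa}$ valid on all of $[-b,b]$. At $-b$ the solution $\omega_-$ is asymptotic to the first one. Since $\re\int_{-b}^{x_0}\kappa\ge0$, this is still true at $x_0$. Hence $|\gamma|$ is large.

\emph{Step 4: bounded $\sigma$.} Take $\Omega$ large and put $t=x/a$ and $U=e^{i\pi/4}\sqrt{jv}\,a^2$, so that $\re U>0$. After removing the first-order term, \eqref{second} becomes $y_{tt}=(U^2(t^2-1)+O(1))y$.

The function $\xi=\int_1^t(t^2-1)^{1/2}$ maps the upper half-plane onto the complement of the half-strip $\{\re\xi\ge0,\ -\pi/2\le\im\xi\le0\}$. Nearly horizontal rays from the left are progressive for $U\xi$. They give a solution $y_1\sim(t^2-1)^{-1/4}e^{U\xi}$, valid in and slightly beyond the closed upper half-plane, away from $\pm1$. From the positive $x$-axis we obtain $y_0\sim(t^2-1)^{-1/4}e^{-U\xi}$, valid on $x\ge x_0$ and, along a segment in the $\xi$-plane, at $t=2$. Let $y_2$ and $y_3$ be the corresponding solutions with $t$ replaced by $-t$, in this order for $y_0$ and $y_1$.

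Evaluating at $t=\pm2$ and $t=0$, we find the Wronskians
\[
\mathcal W_{01}\sim-\mathcal W_{23}\sim2U,\qquad
\mathcal W_{03}\sim\mathcal W_{12}\sim-2iUe^{-i\pi U/2},\qquad
\mathcal W_{13}\sim-2Ue^{-i\pi U/2}.
\]
The identity $\mathcal W_{02}\mathcal W_{13}=\mathcal W_{01}\mathcal W_{23}+\mathcal W_{03}\mathcal W_{12}$ then determines $\mathcal W_{02}$. By Step 2, $y_0$ and $y_2$ have the same Cauchy data at $x_0$ as $\omega_+$ and $\omega_-$, projectively and up to $O(e^{-c_1\sqrt j})$. Take $\omega_1\propto y_1$. Then $\mathcal W_{02}y_1/(\mathcal W_{21}y_0)$ at $x_0$ is the sum of the two main terms in \eqref{gamma}. Outside $[\sigma_-,\sigma_+]$ one of them dominates, and $|\gamma|\ge1/2$.
\end{proof}

\subsection{Removing an eigenvalue to infinity}
We add two perturbations supported in $[x_0,x_0+1]$. The \emph{mirror} adds to $V$ the derivative of $\beta_0(x-x_0)^N$, cut off smoothly on the right. The non-shear part is
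\[
g=\beta_0\sum_{n\ge2j_0}(n/2)^{-N/2}G_n\big(\sqrt{n/2}\,(x-x_0)\big)e^{iny}+\text{c.c.},
\]
with $G_n$ bounded in $C_c^\infty(1,2)$. Derivatives of order $r$ of both perturbations are $O((x-x_0)^{N-2r-2})$. We take $\beta_0$ small, and $|g|\to0$ as $j_0\to\infty$.

Treat both as sources in Lemma~\ref{lem:cav}, and write $\omega=\omega^\circ+\sum z_j\phi_je^{ijy}+\text{c.c.}$ The sources created by $\phi_j$ are $O(k^{C-N/2})$, because the perturbations vanish to high order at $x_0$. The pairing of the sources with $\chi_j$ gains the same factor. Here and below, exponents $C$ do not depend on $N$.

By \eqref{triad}, the mirror contributes $r_jz_j$ to $\int\chi_jf$, where
\[
r_j\sim-ij\beta_0N!\,(2\sqrt j\hat\kappa)^{-N-1}.
\]
After division by $r_j$, the equations for the active modes become
\begin{equation}\label{reduced}
e_jz_j+\sum_l\mathsf A_{jl}\bar z_l=O\big(k^C\|\omega^\circ\|_X\big),\qquad e_j=1-\gamma_j/r_j .
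\end{equation}
Here $\mathsf A_{jl}=0$ if $j+l<2j_0$. Otherwise \eqref{triad} gives, with $\hat G$ the Laplace transform,
\[
\mathsf A_{jl}=\frac3{N!}(2\hat\kappa_j)^N\big(\hat\kappa_j-\overline{\hat\kappa_l}\big)\,
\hat G_{j+l}\big(\hat\kappa_j+\overline{\hat\kappa_l}\big)+o(1).
\]
The Neumann series for the other modes gives $\|\omega^\circ\|_X\le k^{C-N/2}|z|$. It converges since the perturbations are small.

\begin{lemma}[Cavity]\label{lem:hotel}
The parameters can be chosen so that the module has index $+1$ and exactly one root, which is simple and exceeds $1$, and so that $T\ne0$ on $(0,1]$. For large $\lambda$, the left side of \eqref{reduced} has a bounded inverse. This last property is unaffected by small $R$ and by changes of the profile outside $[-b,b]$. There is $W_*$ such that each input in $[W_*,W_*+1]$ has a partner of index $+1$ without roots, with $V\ge1/2$.
\end{lemma}

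\begin{proof}
By \eqref{gamma}, $e_j\to1$ on compact subsets of $(\sigma_-,\sigma_+)$. Near $\sigma_\pm$, on the scale $j^{-1/2}$, the point $e_j$ follows a logarithmic spiral $1-e^{i\alpha}e^{t\Phi_\pm'(\sigma_\pm)}$, $t\in\R$. The error is $o(1)$ in the spherical metric, and only the phase $\alpha$ depends on $j$.

\emph{Low modes.} Adding $c$ to the whole profile replaces $\sigma$ by $\sigma-ic$. For all but countably many $c$, the shear with its mirror has no real eigenvalue in any mode. In a complex neighbourhood of $\sigma_\pm$, the set $\{|e_j|\le j^{-2}\}$ is covered by $O(\sqrt j)$ discs of radius $O(j^{-5/2})$. By the Borel--Cantelli lemma, we can choose $c$ such that also $|e_j|\ge j^{-2}$ for all real active $\sigma$ and all large $j$. For large $j_0$, there is then no root until the mode $j_0$ becomes active. Bounded $\lambda$ are covered by stability, which also gives the index and the claim on $T$.

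\emph{Choice of $G_n$.} As $\sigma$ varies, the arguments of $\hat G$ trace three simple arcs. The one for $l=j$ is real. The two for $l=j\pm1$ are complex conjugate and disjoint from the real axis. By Mergelyan's theorem, Laplace transforms of functions in $C_c^\infty(1,2)$ are dense in the continuous functions on the union of these arcs. Given $A>0$ and unit numbers $\vartheta_j$, we can therefore arrange, as accurately as we wish,
\[
\mathsf A_{jj}=A,\qquad\mathsf A_{j,j+1}=A\vartheta_j,\qquad\mathsf A_{j+1,j}=A\bar\vartheta_j\qquad(j\ge j_0).
\]
For two active modes, put $Z=z_j+\bar\vartheta_jz_{j+1}$. The homogeneous equations give $Z=-A(e_j^{-1}+\bar\vartheta_j^2e_{j+1}^{-1})\bar Z$. If one of the two numbers $e_j,e_{j+1}$ vanishes, they give $z=0$ directly. The system is thus invertible when
\begin{equation}\label{margin}
A\,|e_j^{-1}+\bar\vartheta_j^2e_{j+1}^{-1}|\ge2 .
\end{equation}

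The window has length about $3$, and $\sigma_j-\sigma_{j+1}\approx2$. So one of $e_j,e_{j+1}$ is always $1+o(1)$, and the other is near a spiral. A spiral meets the unit circle in a countable set. We can therefore choose $\vartheta_j$ such that $-\vartheta_j^2$ avoids the spiral of $e_j$ at $\sigma_+$, and $-\bar\vartheta_j^2$ avoids the spiral of $e_{j+1}$ at $\sigma_-$. The phases range over a compact set, so the distances can be bounded below uniformly in $j$. Hence \eqref{margin} holds for large $A$. If only one mode is active, then $e_j\approx1$ and $A\gg1$. Compactness of the Riemann sphere makes the inverse uniformly bounded, so the approximations above do no harm. Small $R$ and distant changes of the profile affect only the $o(1)$ terms.

\emph{The root.} While $j_0-1$ and $j_0$ are both active, they are not coupled at leading order. The determinant for $j_0$ is $|e_{j_0}|^2-|\mathsf A_{j_0j_0}|^2$. For large $A$ it has exactly one zero along the spiral at $\sigma_-$, and this zero is transversal. By Cauchy's estimates, the errors $O(k^{C-N/2})$ are small in $C^1$. So there is exactly one root, and it is simple.

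Finally, choose $W_*$ before $j_0$, so large that $V+W_*$ is tame. The partner is then given by the implicit function theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:states}: assembly}\label{sec:assembly}

\subsection{Choice of modules}
Fix the cavity and make its root $\mu_r$ coupled by Lemma~\ref{lem:couple}. The added perturbation is small and lies where $\phi_j$ and $\chi_j$ are exponentially small, so Lemma~\ref{lem:hotel} is unaffected.

Next fix a switch with output $W_0<W_1$, root $\mu_0<1$ and $T(\mu_r)\ne0$. Truncate it and make its root coupled. A small change of its profile makes $\sqrt{\mu_0/\mu_r}$ irrational.

Choose points $\mu_0<\mu_1<\dots<\mu_r$ with spacings in $[\epsilon,2\epsilon]$ and rationally independent square roots. Choose the interior ones away from the zeros of the transfer matrices of the switch and the cavity. Take relays with coupled roots $\mu_{l-1},\mu_l$. Passing the output of each partner to the next changes $W$ by $O(\epsilon)$ in total. Then take finitely many amplifiers, which raise $W$ into $(W_*,W_*+1)$.

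Order the modules from right to left as switch, relays, amplifiers, cavity. Each $\mu_l$ is a coupled simple root of exactly two modules, and $T(\mu_l)\ne0$ for all the others. The partners form a chain with matching inputs and outputs, and none of them has a root.

Let $M$ be a large constant, to be fixed in Section~\ref{sec:large}. Far from the centre of each module, raise both ends of its profile to $M$ by tame ramps. By stability and Lemmas~\ref{lem:abs} and \ref{lem:hotel}, all properties persist once the relays are retuned. The non-shear parts and $W$ remain bounded independently of $M$. On the left, append the tame shear module $V=M+t\eta(x)$, where $\eta\in C_c^\infty$, $\int\eta=1$ and $t\in[0,1]$.

For a large integer $n$, put
\[
\ell=n^3+O(1),\qquad R=2\pi M(n+\sqrt2)n^{-3},\qquad D=n^{3/2},\qquad\varepsilon=e^{-R\ell/2}.
\]
Then $RD\to0$, $R\ell\to\infty$, and $e^{-cD}\ll\varepsilon^2$ for every $c>0$. Retune the relays so that the pairs of roots coincide for this $R$. Define $q$ on $\T_\ell$ by placing the modules at distances $D+O(1)$, with $q=(R,M)$ elsewhere. The $O(1)$ terms are chosen below. Put $f=q\cdot\nabla q-\Delta q$.

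\subsection{The second steady state}
The periodic solution of \eqref{mean} with zero mean is given by \eqref{volterra} with $\tau$ extended periodically; for $\lambda=0$ one takes the limit. For $|x-x'|\le CD$, the periodic images add to the kernel the divided difference of $\nu e^{\nu(x-x')}/(e^{\nu\ell}-1)$ at $\nu_\pm$. This is $O(1/R\ell)$ if $\lambda\le R^2/8$, and exponentially small in $n$ for other bounded $\lambda$.

Eliminate the mean, and compare the result with a tame shear on the torus, as in Section~\ref{sec:modules}. The nonzero modes decay exponentially in the gaps, while \eqref{volterra} transmits only to the left. We conclude that, for bounded $\lambda$,
\begin{equation}\label{tri}
\begin{minipage}{0.85\textwidth}
the operator on the torus is within $o(1)$ of a bounded block triangular operator whose diagonal blocks are those of the modules.
\end{minipage}
\end{equation}

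The chain of partners solves the steady equation with force $f$ up to $o(1)$. Its diagonal blocks are invertible. By \eqref{tri} and the implicit function theorem in exponentially weighted spaces, there is a steady state $p$ with the same mean as $q$ that converges to the partners near the modules. The difference $W=V_p-V_q$ is bounded, with $\|W\|_{L^1}\le C/R$ and $\|W'\|_{L^1}\le C$. The non-shear part of $p$ is $O(e^{-cD})$ on $\operatorname{supp}\eta$. Hence $\partial_t(p-q)=O(e^{-cD})$.

\subsection{Bounded eigenvalues}
Fix $\lambda_0$. By \eqref{tri}, for large $n$ the operator $L_p$ has no eigenvalue in $[0,\lambda_0]$. The same holds for $L_q$ outside fixed small neighbourhoods of the $\mu_l$.

Near $\mu=\mu_l$, reduce to the two null vectors. Up to a nonvanishing factor and an error $O(e^{-cD})$, the determinant is
\[
(\lambda-\mu)^2\det\big(I-\varepsilon\mathsf T(\lambda)\big)=(\lambda-\mu)^2-\varepsilon\,\mathsf t(\lambda)+O(\varepsilon^2),
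\qquad\mathsf t=(\lambda-\mu)^2\tr\mathsf T .
\]
Here $\mathsf T$ is the product of the transfer matrices and of the rotations by $k_R$ times the lengths of the gaps, taken once around the torus. The function $\mathsf t$ is bounded, with Lipschitz constant $O(\ell)$.

The number $\mathsf t(\mu)$ is the trace of a product of nonzero matrices, two of which have rank one, separated by rotations. Suitable rotations make it negative. By Kronecker's theorem, bounded changes of the gaps and of $\ell$ achieve $\mathsf t(\mu_l)\le-c<0$ for all $l$ at once. The determinant is then at least $c\varepsilon/4$. So $L_q$ has no eigenvalue in $[0,\lambda_0]$ either.

Finally, $(-1)^{\dim E^u(u)}$ is the Leray--Schauder index of $(-\Delta)^{-1}L_u$. The shear operators used in the elimination have index $+1$. By \eqref{tri}, the index is thus the product of the indices of the modules. It is $+1$ for $p$ and $-1$ for $q$.

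\section{Proof of Theorem~\ref{thm:states}: large eigenvalues}\label{sec:large}

\begin{proposition}\label{prop:large}
For suitable $M$ and $\lambda_0$, and for large $n$, the set of $t\in[0,1]$ for which $L_p$ or $L_q$ has an eigenvalue in $[\lambda_0,\infty)$ has measure less than $1/2$.
\end{proposition}

\begin{proof}
We choose $M$ large, then $\theta$ small, then $\lambda_0$ large, and finally $n$. Constants $C$ do not depend on $M$, while constants $C_M$ may. A term is \emph{negligible} if it is $O(k^{30-s})$. Let $u\in\{p,q\}$, let $\bar V$ be the mean of its profile, and let $\omega$ be a real eigenfunction.

The number $\alpha=R\ell/2\pi\bar V$ equals $n+\sqrt2+O(R)$, and $|\partial_t\alpha|\asymp R$. Hence
\begin{equation}\label{dioph}
\operatorname{dist}(l\alpha,\Z)\ge\tfrac14|l|^{-5}\qquad(l\ne0)
\end{equation}
holds automatically for $|l|\le cR^{-1/2}$. For the other $l$ it fails on a set of $t$ of total measure $o(1)$, which we discard.

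\emph{Step 1: concentration near the $x$-direction.} Use the weight $\varpi_j=(1+(|j|-\theta k)_+)^{s-10}$. Localize $\omega$ to each module, and to the rest of the torus, by cutoffs varying on the scale $D$. Apply Lemma~\ref{lem:abs} or \ref{lem:cav} to the modes $|j|>\theta k$. By the second estimate in \eqref{abs}, the cutoff errors are $O(1/\theta D)$. They are exponentially small when paired with $\chi_j$. The terms $\cB(g,\psi)$ and the mirror are absorbed, since they are small.

By Lemma~\ref{lem:hotel}, $|z|\le k^C\|\omega^\circ\|_X$. The active modes therefore feed back only $k^{s+C-N/2}\|\omega^\circ\|_X$ in the weighted norm. So $\|\varpi\omega^\circ\|_X$ is bounded by a constant times the norm of the modes $|j|\le\theta k$. We normalize the latter to be $1$. The part $\omega_{\rm lo}$ with $|j|\le2\theta k$ then solves the equation up to an error that is negligible in $Y$.

On these modes, $L_u-\lambda$ is elliptic away from $D_x=\pm k$. Apply nested smooth cutoffs in $D_x/k$. Each commutator gains a factor $k^{-1}$, and maps $X$ to $Y$, because the derivatives of the coefficients are integrable. We obtain $\omega_{\rm lo}=\omega_++\bar\omega_++{}$negligible. Here $\omega_+$ has $|D_x-k|\le k/4$, and $(L_u-\lambda)\omega_+$ is negligible in $Y$.

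\emph{Step 2: a gauge transformation.} Write $u=(R,\bar V)+b$. The constant-coefficient part has the symbol
\[
d(\xi_1,j)=-(i\xi_1-\nu_j)(i\xi_1-R+\nu_j),\qquad
\nu_j=\tfrac R2+i\big(\lambda-j^2-\tfrac{R^2}4-ij\bar V\big)^{1/2}.
\]
It vanishes at the point $k(\bar V,-R)/|\bar u|$. Let $\xi_2$ be the integer nearest to the second component of this point. Let $\xi_1\in\frac{2\pi}\ell\Z$ be nearest to $\im\nu_{\xi_2}$. We call $\xi$ the \emph{label}. For $|m|\le4\theta k$,
\begin{equation}\label{nu}
|\nu_{\xi_2+m}-i\xi_1|\le C(1+|m|),\qquad|\re\nu_{\xi_2+m}|\ge M|m|/8k .
\end{equation}

Solve $(2i\xi\cdot\nabla-\bar V\partial_y)\phi=i\xi\cdot b$. For the mode $l\ne0$ of $\phi$, this is a first-order equation whose monodromy exponent is
\[
l\ell\bar V/2\xi_1+2\pi il\alpha+iO(l\ell/k).
\]
By \eqref{dioph}, $\phi_l$ and its derivatives are bounded by $C$ in $L^\infty$ and by $C\min(\ell,k/M)+C$ in $L^1$, with rapid decay in $l$. The mode $l=0$ satisfies $\|\phi_0'\|_{L^1}\le C$, since $|\xi_2/\xi_1|\le3R/M$.

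The function $A=e^{-i\xi\cdot(x,y)-\phi}\omega_+$ satisfies $d(\xi-i\nabla)A+\cP A={}$negligible, where
\[
\cP=(b_2-2\phi_y)\Big(\partial_y-\frac{\xi_2}{\xi_1}\partial_x\Big)+\frac{i\bar V}{\xi_1}\phi_y\partial_x+(b+Re_1)\cdot\nabla\phi-\Delta\phi-\nabla\phi\cdot\nabla\phi+\cP_1 .
\]
The nonlocal part $\cP_1$ has integrable coefficients and size $C_M/k$. Put
\[
\|A\|_*^2=\sum_m\sup_n\big\|\big(A_m,(1+|m|)^{-1}A_m'\big)\big\|_{L^2(I_n)}^2 .
\]
Each coefficient of $\cP$ is the sum of a part bounded by $C$ and a part with integrable norm at most $C_M$. Applying $\cP$ costs a factor $1+|m|$ in the mode $m$. In the mode $0$, the term $b_2\partial_y$ involves only the non-shear part of $b$. Hence
\begin{equation}\label{row0}
\|(\cP A)_0\|_{Y}\le\big(C\min(\ell,k/M)+C_M\big)\|A\|_* .
\end{equation}

Up to a negligible error, $A$ has frequencies $|D_x|\le k/2$ and $|m|\le4\theta k$. There the second factor of $d$ has an inverse of norm $C/k$. By \eqref{nu}, in a mode $m\ne0$ the inverse of $d$ has norm at most $C/M|m|$ on bounded sources, and at most $C(1/k+1/M|m|\ell)$ on sources in $Y$. In the mode $0$, modulo constants, its norm on $Y$ is at most $C/k$, because $|\im\nu_{\xi_2}-\xi_1|\le\pi/\ell$. So $d^{-1}\cP$, modulo constants, has norm at most $C/M+C_M(\theta+1/k+1/\ell)$. We make this small. The same bounds hold with an extra weight $1+|m|$.

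Two consequences follow. First, we can normalize $A$ to have mean $1$, and then $A-1$ and $\partial_yA$ are $O(1/M)$. Averaging the equation and using \eqref{row0} gives $\ell|d(\xi)|\le Ck/M$. If $\xi_2=0$, then $|d(\xi)|\ge R\xi_1$, which contradicts $R\ell\to\infty$. Hence $\xi_2\ne0$ and $k\ge c/R$.

Second, suppose $B$ has zero mean, has the same frequency localization as $A$, and solves $(d+\cP)B=F$. Then $\|B\|_*\le C(1/k+1/M\ell)\|F\|_Y$, and \eqref{row0} gives
\begin{equation}\label{solv}
\Big|\int F_0\,dx\Big|\le\frac CM\|F\|_Y+\text{negligible}.
\end{equation}

\emph{Step 3: dependence on $t$.} Suppose $(\lambda,t)$ and $(\lambda',t')$ are real eigenpairs of the same family, $p$ or $q$, with the same label. Use the gauge of the first for both; the two gauges differ by $o(1)$. The difference $A'-A$ of the normalized amplitudes solves the equation for the first pair, with source
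\[
F=(t-t')\eta\,(i\xi_2+\phi_y+\partial_y)A'-(\lambda-\lambda')A' .
\]
We have omitted negligible terms and terms that are $o(|\xi_2||t-t'|)$ in $Y$. The latter include the effect of $\partial_t(p-q)=O(e^{-cD})$. By \eqref{solv},
\[
\big|i\xi_2(t-t')-\ell(\lambda-\lambda')\big|\le\frac CM\big(|\xi_2||t-t'|+\ell|\lambda-\lambda'|\big)+\text{negligible}.
\]
One term on the left is real and the other is imaginary. For large $M$, the difference $t-t'$ is therefore negligible.

Each label thus excludes a set of $t$ of diameter $O(|\xi|^{30-s})$. Only labels with $|\xi|\ge c/R$ occur. The total excluded measure is $O(\ell R^{s-32})=o(1)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:states}]
Fix a disc $U$ inside one of the amplifiers, and a sequence $h_i\in C_c^\infty(U)$ with dense span. Replace $q$ by $q+\nabla^\perp h$, where $h=\sum a_ih_i$ and $|a_i|\le1$. Scale the $h_i$ so that all such $h$ are smaller than $e^{-\ell}$ in $C^{2s}$. All the arguments above then hold uniformly in $h$. So for every $h$, both states satisfy \ref{A1} for a set of $t$ of measure at least $1/2$.

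By Lemma~\ref{lem:generic}, for every $t$, condition \ref{A2} holds at $q$ for almost every $(a_i)$ with respect to the product measure. Fubini's theorem gives a pair $(t,h)$ for which all the conditions hold.
\end{proof}

\section{Conclusions}

We have shown that steady two-dimensional Navier--Stokes flow on a flat torus need not admit an inertial manifold in the classical Lipschitz form, nor a $C^1$ inertial manifold of any form. The obstruction is local at two steady states, so no modification of the equation away from the attractor can remove it. This contrasts with the situation on the sphere \cite{IKX}.

Our torus is long, and the force has finite, though arbitrarily high, smoothness. Two cases are left open. The first is that of zero mean velocity. In our proof, the mean flow confines the nearly real eigenvalues to one direction in frequency space, and without it every direction would have to be controlled. The second is that of graphs of odd dimension that are not differentiable at $p$. Such a graph would be excluded by \ref{A2} at $p$. We have not proved this, because $p$ cannot be perturbed locally without disturbing the cavity of $q$.

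\appendix
\section{Generic non-resonance}\label{app}

Generic simplicity of eigenvalues goes back to Uhlenbeck \cite{Uhlenbeck}. We need to exclude linear relations between the eigenvalues of a non-self-adjoint operator, using only perturbations in a given disc.

\begin{lemma}\label{lem:generic}
For almost every $(a_i)$, the flow $q+\nabla^\perp h$ satisfies \ref{A2}.
\end{lemma}

\begin{proof}
Work near a given $h$, with finitely many non-real eigenvalues enclosed by contours symmetric about the real axis. Form the product of $\sum_S\lambda-\sum_{S'}\lambda$ over all pairs of subsets with different numbers of elements in the upper half-plane. It is analytic in $h$, and it vanishes if an odd set $S$ has a real sum, as one sees by taking $S'=\bar S$. Countably many such products cover all cases.

If a product does not vanish identically, each of its zeros lies on a regular hypersurface defined by one of its partial derivatives in the $a_i$. So its zero set is null. Suppose it does vanish identically. Near a point where the number of distinct eigenvalues is maximal, one factor vanishes identically. We obtain an identity
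\begin{equation}\label{relation}
\sum_i\epsilon_i\tr\big(L\,P_i\big)=0,\qquad\epsilon_i\ne0,
\end{equation}
where the $P_i$ are the Riesz projections of disjoint small circles $\Gamma_i$ that do not enclose $0$.

The left side is holomorphic on a ball of velocity perturbations in $L^4$, since the form $\int\chi\cB(h,\psi)$ is bounded by $C\|\nabla h\|_{L^4}\|\psi\|_{H^2}\|\chi\|_{H^2}$. So \eqref{relation} extends to this ball. We may therefore assume that the flow vanishes in a small disc $U'\subset U$ centred at $0$.

Let $S_z$ be the inverse of $\psi\mapsto(L-z)\Delta\psi$. Differentiate \eqref{relation} in $n$ directions $h_1,\dots,h_n$ with disjoint supports in $U'$. The perturbation series \cite[II.2]{Kato} gives
\begin{equation}\label{loops}
\sum_i\epsilon_i\oint_{\Gamma_i}\sum\tr\big(\cB(h_1,\cdot)S_z\,\cB(h_{i_2},\cdot)S_z\cdots\cB(h_{i_n},\cdot)S_z\big)\,dz=0,
\end{equation}
where the inner sum runs over cyclic orders. We have
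\[
\int\chi\,\cB(h,\psi)=\int h\,\cD(\psi,\chi),\qquad\cD(\psi,\chi)=\{\Delta\psi,\chi\}+\Delta\{\chi,\psi\}.
\]
Hence \eqref{loops} is a pointwise identity at distinct points $x_1,\dots,x_n\in U'$.

In $U'$, the kernel of $S_z$ is an analytic function plus a constant multiple of
\[
z^{-1}\big(1-J_0(\sqrt z\,|x-x'|)\big)\log|x-x'| .
\]
The logarithms of the mutual distances are algebraically independent over meromorphic functions, by monodromy. Extract the coefficient of the product of logarithms along the chain $x_1,x_3,x_4,\dots,x_n,x_2$. Only the two orientations of this chain contribute. The remaining factor, which joins $x_1$ to $x_2$, contributes its polar parts in $z$. The resulting identity is entire in $x_3,\dots,x_n$.

Let $z_1$ be an enclosed eigenvalue of largest modulus. Write its top polar coefficient as $\sum_a\psi_a\otimes\chi_a\ne0$, with eigenfunctions $\psi_a$ and adjoint eigenfunctions $\chi_a$. Put $\varkappa^2=-z_1$ and $x_i=ry_i$ for $i\ge3$, with real $y_i$, and let $r\to\infty$ with $\varkappa r>0$. The contribution of this polar coefficient grows faster than all others. Each Bessel factor becomes a plane wave $e^{\zeta\cdot x}$ with $\zeta\cdot\zeta=-z_1$. For two such waves,
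\[
\cD(e^{\zeta\cdot x},e^{\zeta'\cdot x})=(\zeta\times\zeta')(z_1-2\zeta\cdot\zeta')\,e^{(\zeta+\zeta')\cdot x}.
\]
This is antisymmetric in $(\zeta,\zeta')$, and nonzero for generic $y_i$. Let $E$ and $E'$ be the waves in the directions of $y_3$ and $y_n$. The leading term gives
\[
\sum_a\cD(\psi_a,E)(x_1)\,\cD(E',\chi_a)(x_2)+(-1)^n\sum_a\cD(\psi_a,E')(x_2)\,\cD(E,\chi_a)(x_1)=0 .
\]
Taking $n=4$ and $n=5$ shows that the first sum vanishes for all $E$, $E'$, $x_1$ and $x_2$.

For $E=e^{\zeta\cdot x}$ we compute
\[
\cD(\psi,E)=E\,(2\zeta\cdot\nabla-z_1)(\zeta\times\nabla\psi),\qquad
\cD(E,\chi)=-E\,(\Delta+2\zeta\cdot\nabla)(\zeta\times\nabla\chi).
\]
If the first expression vanishes for all $\zeta$, its odd part shows that $\psi$ is constant in $U'$. If the second vanishes, its even part shows that $\chi$ is affine up to a multiple of $|x|^2$. That multiple is zero, since $\Delta(\Delta+z_1)\chi=0$ in $U'$. Affine functions solve the adjoint equation locally for every flow. In both cases, unique continuation shows that the corresponding velocity field is constant on the torus, hence zero.

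Both maps are therefore injective on eigenfunctions, and so is their tensor product. This contradicts $\sum_a\psi_a\otimes\chi_a\ne0$.
\end{proof}

\end{document}
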